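# Gravitational radiation and the decay of bound systems of galaxies in scalar gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider arbitrarily large solutions of the Nordström–Vlasov system, without symmetry, whose matter is concentrated in $N\ge2$ bodies. We prove that gravitational radiation rules out bounded orbits. Unless the bodies come close to each other or lose their identity, all their mutual distances tend to infinity outside a set of times of density zero, and the lifetime of a bound system obeys a uniform bound. The bodies need not be stable or close to equilibrium, and neither weak fields nor slow motion are assumed. We also show that the exterior field of an isolated galaxy relaxes to the set of boosted static fields. The proofs rest on a rigidity theorem for non-negative sources of the wave equation which do not radiate.

## 1. Introduction

In Newtonian stellar dynamics a collisionless system of stars obeys the Vlasov–Poisson equations
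$$\partial_tf+v\cdot\nabla_xf-\nabla_xV\cdot\nabla_vf=0,\qquad \Delta V=4\pi\int f\,dv .$$
The Newtonian field carries no waves, and bodies can circle each other forever. This is so for point masses, and also for extended self-gravitating bodies such as the binary stars of McCann [15]. In a relativistic theory such motions are expected to be impossible, because an orbiting system radiates.

For the Einstein equations this expectation is hard to prove. Time-periodic asymptotically flat space-times are stationary near infinity [1, 5], but these results do not reach the bodies. Static configurations of several bodies are excluded under a separation condition [4].

Calogero [6] introduced the Nordström–Vlasov system as a setting in which the effect of radiation on the dynamics could be studied rigorously, and he constructed its spherical steady states. The system has global classical solutions for large data [7], and small solutions disperse [11, 19]. Polytropes are orbitally stable, and solutions whose energy is at least their mass satisfy a dispersion estimate [9]. The radiated power has been computed in the slow motion limit [3]. To our knowledge, no earlier result shows that radiation changes the long time behaviour of large solutions.

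In this paper we show that the $N$-body problem of this theory has no bounded motions without close approaches. A *body* is any concentration of stars which keeps a bounded radius and a positive mass. Bodies may pulsate, spin, exchange stars and move at relativistic speed. Their distances are only required to exceed an explicit multiple of their radii.

The first half of our strategy is that of Komech, Spohn and Kunze [13] for one rigid particle coupled to a wave field: the radiated energy is finite, so limits at late times do not radiate. In [13] a Wiener condition on the fixed shape of the particle then forces its acceleration to vanish. For several rigid charges, the effective dynamics was derived in [14] on the Coulomb time scale. In our problem the shapes are unknowns, and the waves emitted by one body might cancel those of another. We exclude this by combining unique continuation with the positivity of the source. The argument shows that the outermost body is anchored to a straight world line. That body can then be removed, and the argument repeated. In the end all the bodies are at rest in one frame, which is incompatible with their mutual attraction.

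Section 2 recalls the equations. Section 3 contains the results and their proofs. We use the units of [6] and write $\Box=-\partial_t^2+\Delta$. The space-time gradient is denoted by $\partial$.

## 2. The Nordström–Vlasov system

Put $p^0=\sqrt{1+|p|^2}$ and $S=\partial_t+(p/p^0)\cdot\nabla_x$. In the Einstein frame of [6] the system reads
$$\Box\phi=\mu,\qquad Sf-\Big[(S\phi)\,p+\frac{\nabla\phi}{p^0}\Big]\cdot\nabla_pf=0. \tag{2.1}$$
The source, the number density of the stars and their stress-energy tensor are
$$\mu=e^{4\phi}\int f\,\frac{dp}{p^0},\qquad n=e^{3\phi}\int f\,dp,\qquad T^{\alpha\beta}=e^{4\phi}\int p^\alpha p^\beta f\,\frac{dp}{p^0}.$$
We write $\rho=T^{00}$. The characteristics of the Vlasov equation transport the measure $e^{3\phi}f\,dx\,dp$, and along them
$$\frac{d}{dt}(e^{\phi}p)=-\frac{e^{\phi}}{p^0}\nabla\phi. \tag{2.2}$$
Moreover $\partial_\alpha T^{\alpha\beta}=-\mu\,\partial^\beta\phi$. This gives the local conservation law for the energy
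$$\mathcal E=\int\Big(\rho+\tfrac12|\partial\phi|^2\Big)dx .$$

**Definition 1.** For $A>0$, let $\mathcal S_A$ be the set of solutions $(f,\phi)\in C^1(\mathbb R^7)\times C^2(\mathbb R^4)$ such that $f$ has compact support on bounded time intervals, $\phi(t)\in L^6$ for all $t$, and
$$0\le f\le A,\qquad e^\phi\le A,\qquad \mathcal E\le A .$$

This is not a smallness condition. By [7] and finite speed of propagation, all smooth data with $f\geq0$ compactly supported, $\phi=O(|x|^{-1})$ and $\partial\phi=O(|x|^{-2})$ launch a solution in some $\mathcal S_A$. Indeed, $f$ is constant on characteristics, and since $\mu\ge0$ the field lies below the bounded free wave with the same data.

The retarded and advanced potentials of a source are
$$\mathcal G_{\rm ret}\mu(t,x)=-\frac1{4\pi}\int\mu(t-|y|,x+y)\frac{dy}{|y|},\qquad \mathcal G_{\rm adv}\mu(t,x)=-\frac1{4\pi}\int\mu(t+|y|,x+y)\frac{dy}{|y|}.$$
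For a uniformly moving source $\mu=\bar\mu(x-vt)$ with $|v|<1$, both equal $(G_v*\bar\mu)(x-vt)$, where
$$G_v(y)=-\frac1{4\pi\sqrt{y\cdot M_vy}},\qquad M_v=(1-|v|^2)I+v\otimes v. \tag{2.3}$$

## 3. Systems of $N$ bodies

### 3.1. The results

Fix $N\ge1$, radii $R_1,\dots,R_N>0$, a mass $m>0$ and a speed $\theta\in(0,1)$.

**Definition 2.** A *configuration* on an interval $J$ is a family of curves $c_1,\dots,c_N:J\to\mathbb R^3$ with Lipschitz constant $\theta$ such that
$$|c_i(t)-c_j(t)|\ge\frac{20}{1-\theta}\max(R_i,R_j),\qquad i\ne j,\quad t\in J. \tag{3.1}$$
Let $B_j(t)$ be the closed ball with centre $c_j(t)$ and radius $R_j$. The $j$-th *tube* is the set $\{(t,x):x\in B_j(t)\}$. Put
$$H_\eta(t)=\Big\{x:\min_j|x-c_j(t)|\le1/\eta\Big\}\setminus\bigcup_jB_j(t).$$
A solution is an *$N$-body state of accuracy $\eta$* on a bounded interval $J$, with this configuration, if
$$\int_{B_j(t)}n\,dx\ge m\quad\text{for all $j$ and $t\in J$},\qquad \frac1{|J|}\int_J\int_{H_\eta(t)}n\,dx\,dt\le\eta .$$

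Thus a thin halo of stars is allowed around the bodies. Distant matter and incoming radiation are arbitrary. Our main result is the following.

**Theorem 1.** *Let $N\ge2$ and $A,D,\delta>0$. There is $\eta>0$, depending only on $A,D,\delta$ and the parameters fixed above, with the following property. If a solution in $\mathcal S_A$ is an $N$-body state of accuracy $\eta$ on an interval of length $|J|\ge1/\eta$, then*
$$\Big|\Big\{t\in J:\ \min_{i\ne j}|c_i(t)-c_j(t)|\le D\Big\}\Big|\le\delta\,|J| .$$

Taking $\delta=1/2$, we see that in such a state no pair of bodies can stay within distance $D$ for a time $1/\eta$. For exactly isolated bodies the statement becomes the following.

**Corollary 1.** *Let $(f,\phi)\in\mathcal S_A$ and $f=f_1+\dots+f_N$, $N\ge2$, where each $f_j\ge0$ is a non-zero $C^1$ solution of the Vlasov equation in the field $\phi$. Assume that the spatial support of each $f_j(t)$ has diameter at most $R$ for $t\ge0$. Let $c_j(t)$ be the barycentre of the number density of $f_j$. Then $\theta:=\max_j\sup_{t\ge0}|\dot c_j(t)|<1$, and at least one of the following holds.*

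1. *There are close approaches: $\liminf_{t\to\infty}\min_{i\ne j}|c_i-c_j|\le 20R/(1-\theta)$.*
2. *The system disintegrates: for every $D$, the set of times at which $\min_{i\ne j}|c_i-c_j|\le D$ has density zero.*

In particular there are no periodic, quasi-periodic or rigidly rotating systems of separated bodies. The next result applies to a single body, which may itself be a close binary or the remnant of a collision.

**Theorem 2.** *Let $(f,\phi)\in\mathcal S_A$ and let $c:[0,\infty)\to\mathbb R^3$ have Lipschitz constant $\theta$. Assume that*
$$\int_{|x-c(t)|\le R}n\,dx\ge m\quad(t\ge0),\qquad \lim_{t\to\infty}\int_{R<|x-c(t)|<L}n\,dx=0\quad\text{for every }L .$$
*Then every sequence $t_k\to\infty$ has a subsequence along which the following holds. There are $v$ with $|v|\le\theta$ and a non-zero $0\le\bar\mu\in L^2$, supported in $|y|\le3R$, such that*
$$\limsup_k|c(t_k+t)-c(t_k)-vt|\le2R\quad\text{for all }t,$$
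$$\phi(t_k+t,c(t_k)+x)\to(G_v*\bar\mu)(x-vt)\quad\text{in }L^2_{\rm loc}(\{|x-vt|>3R\}).$$

**Remark 1.** The constant $\eta$ comes from a compactness argument and is not explicit. We do not decide which alternative of Corollary 1 occurs for given data, and we do not claim that the interior of a body becomes stationary.

The proofs occupy the next four subsections.

### 3.2. A priori estimates

In this subsection $(f,\phi)\in\mathcal S_A$, and constants depend only on $A$ unless indicated.

**Lemma 1.** *We have $\mu\le\min(\rho,An)$, $\mu^2\le C\rho$ and $n\le C\rho^{3/4}$. There is $q=q(A,m)>0$ such that $\int_Bn\,dx\ge m$ implies $\int_B\mu\,dx\ge q$, at any time and for any measurable $B$. The same holds for the densities of any function $\tilde f$ with $0\le\tilde f\le f$.*

*Proof:* The first bound is immediate. Splitting the momentum integrals at $|p|=L$ and optimizing in $L$, as in [8], we get
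$$\Big(\int f\,\frac{dp}{p^0}\Big)^2\le C\int p^0f\,dp,\qquad \int f\,dp\le C\Big(\int p^0f\,dp\Big)^{3/4}. \tag{3.2}$$
This gives the next two bounds. By the Sobolev inequality, $|\{\phi(t)<-L\}|\le CL^{-6}$. By the Cauchy–Schwarz inequality, $e^\phi n\le(\mu\rho)^{1/2}$. Hence
$$m\le CL^{-3/2}+e^L\Big(A\int_B\mu\,dx\Big)^{1/2},$$
and it suffices to take $L$ large. $\Box$

To pass to the limit in the force $\mu\nabla\phi$ we need strong compactness of $\mu$ in $L^2$, although no uniform bound on the momenta is available. We use Serre's inequality [16, Theorem 2.3]: a compactly supported $C^1$ field $\mathsf T$ of symmetric positive semi-definite matrices on $\mathbb R^4$ satisfies
$$\int(\det\mathsf T)^{1/3}\le C\,\|\operatorname{Div}\mathsf T\|_{L^1}^{4/3}. \tag{3.3}$$
See [20] for an application of (3.3) to the relativistic Vlasov–Poisson system. Let $\mu^{>L}$ denote the contribution of $|p|>L$ to $\mu$.

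**Lemma 2.** *On every unit cube $Q\subset\mathbb R^4$ we have $\|\mu^{>L}\|_{L^2(Q)}\le CL^{-2/5}$. The sources of the solutions in $\mathcal S_A$ form a precompact subset of $L^2_{\rm loc}(\mathbb R^4)$.*

*Proof:* We first show that $\mu^8\le C\det T$. At a point where $\mu>0$, put $s=e^{-4\phi}\mu$ and $\tau=e^{-4\phi}T$. The matrix $\tau$ is positive definite. Lorentz transformations of $p$ preserve $s$, $\det\tau$ and the bound $f\le A$. Choose one which minimizes $\tau^{00}$. Then $\tau^{0a}=0$ for $a=1,2,3$, and after a rotation $\tau$ is diagonal.

Consider the box $K=\{|p_a|^2\le6\tau^{aa}/s,\ a=1,2,3\}$. By Chebyshev's inequality its complement contributes at most $s/2$ to $s$. Therefore
$$\frac s2\le A\int_K\frac{dp}{|p|}\le C|K|^{2/3}\le \frac Cs\,(\tau^{11}\tau^{22}\tau^{33})^{1/3}.$$
Also $s^2\le C\tau^{00}$ by (3.2). Thus $s^8\le C\det\tau$, and $\mu^8\le Ce^{16\phi}\det T\le C\det T$.

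By Lemma 1, $\|\mu\,\partial\phi(t)\|_{L^1}\le C$. Applying (3.3) to $T$ multiplied by a cut-off, we get $\|\mu\|_{L^{8/3}(Q)}\le C$. Since $\|\mu^{>L}\|_{L^1(Q)}\le AL^{-2}$, interpolation gives the first claim.

Let $\zeta\in C_c^\infty(\mathbb R^4)$ and $h=\zeta e^{4\phi}f$. By (2.1), $Sh=g_0+\operatorname{div}_pg_1$, where $h,g_0,g_1$ are bounded in $L^2(\mathbb R^4\times\{|p|\le L\})$ in terms of $A,L,\zeta$. The averaging lemma of DiPerna and Lions [10], in the form used in [8], says that $\int h\psi(p)\,dp$ is then bounded in $H^{1/4}(\mathbb R^4)$ for each $\psi\in C_c^\infty(\mathbb R^3)$. Together with the first claim, this gives precompactness. $\Box$

The next lemma expresses the finiteness of the incoming and outgoing radiation. The flux estimate in its proof is the one used in [7].

**Lemma 3.** *Let $\mathcal G$ be $\mathcal G_{\rm ret}$ or $\mathcal G_{\rm adv}$. The region $|y|>L$ contributes at most $A/L$ to $|\mathcal G\mu|$, and*
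$$\|\phi-\mathcal G\mu\|_{L^8(\mathbb R^4)}\le C .$$

*Proof:* The energy flux through a truncated light cone is at most $\mathcal E$. The field contributes a non-negative density to this flux. The stars contribute at least $e^{4\phi}\int(p^0-|p|)f\,dp\ge\mu/2$. Hence $\int\mu(t\pm|y|,x+y)\,dy\le2A$, which gives the first claim.

Let $w_{t_0}$ be the free wave with the data of $\phi$ at time $t_0$. The Strichartz inequality [17] gives $\|w_{t_0}\|_{L^8(\mathbb R^4)}\le C\|\partial\phi(t_0)\|_{L^2}\le C$. For $t>t_0$ we have $w_{t_0}=\phi-\mathcal G_{\rm ret}(\mu1_{\{t>t_0\}})$. Let $t_0\to-\infty$ and use monotone convergence and Fatou's lemma. The advanced case is the same. $\Box$

### 3.3. Limits which do not radiate

**Definition 3.** A *silent source* on a configuration defined on $\mathbb R$ is a sum $\mu=\sum_j\mu_j$ with the following properties. Each $0\le\mu_j\in L^\infty(\mathbb R;L^2(\mathbb R^3))$ is supported in the $j$-th tube and satisfies $\int\mu_j(t,x)\,dx\ge q$ for some $q>0$ and almost all $t$. Moreover
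$$\mathcal G_{\rm ret}\mu=\mathcal G_{\rm adv}\mu .$$

These potentials are well defined, because a light cone meets each tube in a compact set.

**Proposition 1.** *Let $(f^k,\phi^k)\in\mathcal S_A$, and let curves $c^k_j$ converge locally uniformly to a configuration $(c_j)$ on $\mathbb R$. Assume that*

- *(a) on each bounded time interval, $\int_{|x-c_j^k(t)|\le R_j}n^k\,dx\ge m$ for large $k$;*
- *(b) $n^k\to0$ in $L^1_{\rm loc}$ of the complement of the tubes of $(c_j)$;*
- *(c) $\phi^k-\mathcal G_{\rm ret}\mu^k$ and $\phi^k-\mathcal G_{\rm adv}\mu^k$ tend to zero in $L^8_{\rm loc}(\mathbb R^4)$.*

*Then along a subsequence $\mu^k\to\mu$ and $\phi^k\to\phi=\mathcal G_{\rm ret}\mu$ in $L^2_{\rm loc}$, where $\mu$ is a silent source on $(c_j)$. Moreover*
$$\Big|\int_{-T}^T\!\int\mu_j\nabla\phi\,dx\,dt\Big|\le2A\qquad\text{for all }j\text{ and }T>0. \tag{3.4}$$

*Proof:* By Lemma 2 we may assume that $\mu^k\to\mu$ in $L^2_{\rm loc}$. By Lemma 1, (a) and (b), the limit lies in $L^\infty(\mathbb R;L^2)$, vanishes off the tubes and has integral at least $q$ over each ball $B_j(t)$.

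The potentials truncated to $|y|\le L$ are convolutions with compactly supported finite measures, so they converge in $L^2_{\rm loc}$. By Lemma 3 the remainders are uniformly small. Hence $\mathcal G\mu^k\to\mathcal G\mu$ for both potentials. By (c), $\phi^k\to\mathcal G_{\rm ret}\mu=\mathcal G_{\rm adv}\mu$. The energy bound gives $\nabla\phi^k\rightharpoonup\nabla\phi$ weakly in $L^2_{\rm loc}$.

Fix a smooth function $0\le\chi\le1$ on $\mathbb R^3$, equal to $1$ for $|z|\le2$ and to $0$ for $|z|\ge3$. Put $\chi_j=\chi((x-c_j(t))/R_j)$ and $\beta(P)=P\chi(P/L)$. By (2.2), omitting the index $k$,
$$\frac d{dt}\iint\chi_j\,\beta(e^\phi p)\,e^{3\phi}f=\iint(S\chi_j)\,\beta(e^\phi p)\,e^{3\phi}f-\iint\chi_j\,D\beta(e^\phi p)\nabla\phi\;\frac{e^{4\phi}f}{p^0}.$$
The integral on the left has modulus at most $A$. We have $|\beta|\le3L$ and $|D\beta|\le C$, and $D\beta(e^\phi p)=I$ for $|p|\le L/A$. Integrating in time and using Lemma 2, we obtain
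$$\Big|\int_{-T}^T\!\int\chi_j\mu^k\nabla\phi^k\Big|\le2A+CL\int_{-T}^T\!\int_{2R_j\le|x-c_j|\le3R_j}n^k+CL^{-2/5},$$
where $C$ depends on $A,T,R_j$. Let $k\to\infty$, using (b), and then $L\to\infty$. This gives (3.4). $\Box$

### 3.4. Rigidity of silent sources

We call a configuration on $\mathbb R$ *recurrent* if, for some $D'$, the set
$$\mathcal T=\{t:\ |c_i(t)-c_j(t)|\le D'\text{ for all }i,j\}$$
satisfies $\operatorname{dist}(t,\mathcal T)=o(|t|)$ as $t\to\pm\infty$. The following theorem concerns only the linear wave equation.

**Theorem 3.** *Let $\mu$ be a silent source on a recurrent configuration. Then there is $v$ with $|v|\le\theta$ such that, for every $j$,*
$$|c_j(t)-c_j(0)-vt|\le2R_j\quad\text{for all }t,$$
*and $(\partial_t+v\cdot\nabla)\,\mathcal G_{\rm ret}\mu_j=0$ outside the $j$-th tube.*

We split the proof into five steps. Convolution with a non-negative mollifier on $\mathbb R^4$ preserves the hypotheses, except that it enlarges the radii slightly. The vector $v=\lim c_j(t)/t$ does not depend on the mollifier. So we may assume that the $\mu_j$ are smooth, bounded and supported in the interiors of their tubes, provided that we replace $20$ by $17$ in (3.1). Put $\phi=\mathcal G_{\rm ret}\mu$. In this subsection, constants may depend on the source.

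*Step 1. The system moves uniformly*

For $\nu\in S^2$ let
$$F(s,\nu)=\int\mu(s+x\cdot\nu,x)\,dx .$$
A null plane meets each tube in a set of uniformly bounded diameter, so $F$ is smooth and bounded. Differentiating the identity $\int_{S^2}\delta(t-x\cdot\nu)\,d\nu=2\pi|x|^{-1}1_{\{|t|<|x|\}}$ in $t$, we find
$$0=(\mathcal G_{\rm ret}\mu-\mathcal G_{\rm adv}\mu)(t,x)=\frac1{8\pi^2}\int_{S^2}\partial_sF(t-x\cdot\nu,\nu)\,d\nu .$$
Apply $P(\nabla)$ at $x=0$, where $P$ is any homogeneous polynomial. It follows that $\int P(\nu)F(s,\nu)\,d\nu$ is a polynomial in $s$. It is bounded, hence constant. Therefore $F=F(\nu)$ does not depend on $s$, and $F(\nu)>0$ because $\mu\ne0$. Equivalently, every non-zero null linear form maps the measure $\mu\,dt\,dx$ to a multiple of Lebesgue measure. This property is Lorentz invariant.

For $\tau\in\mathcal T$ we have, with $C$ independent of $\tau$,
$$\operatorname{supp}\mu\subset\{|x-c_1(\tau)|\le C+\theta|t-\tau|\}. \tag{3.5}$$
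Put $s_\nu=\tau-c_1(\tau)\cdot\nu$. By (3.5), on $\operatorname{supp}\mu$ the half-spaces $\{t<\tau\}$ and $\{t-x\cdot\nu<s_\nu\}$ differ only inside the slab $|t-x\cdot\nu-s_\nu|\le C$. This slab has measure $2CF(\nu)$. Comparing $\tau$ with a fixed $\tau_0\in\mathcal T$, we get
$$\tau-c_1(\tau)\cdot\nu=\frac1{F(\nu)}\int_{\tau_0}^\tau\!\int\mu\,dx\,dt+O(1),\qquad\tau\in\mathcal T .$$
Adding the relations for $\nu$ and $-\nu$ shows that the integral equals a constant multiple of $\tau$ plus $O(1)$. Taking $\nu=e_1,e_2,e_3$ then gives
$$c_1(\tau)=v\tau+O(1),\qquad\tau\in\mathcal T, \tag{3.6}$$
for some $v$, necessarily with $|v|\le\theta$. By recurrence, $c_j(t)=vt+o(|t|)$ for all $j$. We rotate the axes so that $v_1=0$, and we put
$$U=\partial_t+v\cdot\nabla,\qquad u=U\phi .$$

*Step 2. The far field is static*

We claim that for every $\varepsilon>0$ there is $C_\varepsilon$ such that
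$$u=0\quad\text{on}\quad\{x_1>C_\varepsilon+\varepsilon(|t|+|x|)\}. \tag{3.7}$$
In this step we work in the Lorentz frame moving with velocity $v$. By (3.5) and (3.6), in this frame
$$\operatorname{supp}\mu\subset\{|x|\le C+\theta_1\operatorname{dist}(t,\mathcal T_1)\}, \tag{3.8}$$
where $\theta_1<1$ and $\mathcal T_1=\sqrt{1-|v|^2}\,\mathcal T$. So for $\varepsilon<1/4$ the support lies in a set $\{|x|\le C_\varepsilon+\varepsilon|t|\}$. Let $r>2(C_\varepsilon+\varepsilon|t|)$. Then every point $(t',y)\in\operatorname{supp}\mu$ with $|t'-t|\le r+|y|$ satisfies $|y|<r$.

We use the classical multipole expansion. Let $Y$ be a spherical harmonic of degree $\ell$ and $P_\ell$ the Legendre polynomial. The Funk–Hecke formula and the substitution $|r\nu-y|=r-|y|z$ give
$$\begin{aligned}\psi(t,r)&:=-r\int_{S^2}Y(\nu)\phi(t,r\nu)\,d\nu\\&=\frac12\int Y\Big(\frac y{|y|}\Big)\int_{-1}^1\mu(t-r+|y|z,y)\,P_\ell\Big(z+\frac{|y|(1-z^2)}{2r}\Big)dz\,dy .\end{aligned}$$
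Expanding the polynomial, we obtain
$$\psi=\sum_{\alpha=0}^\ell a_\alpha(t-r)\,r^{-\alpha}.$$
By the Funk–Hecke formula again, $a_0(s)=\frac1{4\pi}\int Y(\nu)F(s,\nu)\,d\nu$, with $F$ computed in the present frame. This is constant by Step 1. The wave equation $\psi_{tt}=\psi_{rr}-\ell(\ell+1)r^{-2}\psi$ yields
$$2(\alpha+1)\,a_{\alpha+1}'=\big(\ell(\ell+1)-\alpha(\alpha+1)\big)a_\alpha .$$
Hence all the $a_\alpha$ are polynomials.

The value $a_\alpha(s)$ involves only points $(t',y)$ with $|t'-s|\le|y|$. For $s\in\mathcal T_1$, those in $\operatorname{supp}\mu$ satisfy $|y|\le C/(1-\theta_1)$, by (3.8). So $a_\alpha$ is bounded on the unbounded set $\mathcal T_1$, and it is constant. As $Y$ is arbitrary, $\partial_t\phi=0$ for $|x|>2(C_\varepsilon+\varepsilon|t|)$. The boost does not change $x_1$, so transforming back gives (3.7).

*Step 3. Continuation around one body*

We use Holmgren's theorem [12, Theorem 8.6.5]: a solution of $\Box u=0$ which vanishes on one side of a $C^1$ timelike hypersurface vanishes near that hypersurface. The following consequence is a form of the timelike tube theorem [2, 18].

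**Lemma 4.** *Let $\gamma_\sigma(t)\in\mathbb R^3$ be continuous in $(\sigma,t)\in[0,1]\times[t_-,t_+]$, with a Lipschitz constant $\theta'<1$ in $t$. Assume that $\Box u=0$ near all the points $(t,\gamma_\sigma(t))$, and that $u=0$ near those with $\sigma=0$ or $t=t_\pm$. Then $u=0$ near all of them.*

*Proof:* Choose $r>0$ such that the assumed identities hold within distance $3r$ of these points. Mollify $\gamma_\sigma$ in $t$, changing it by less than $r/2$, and let $Z_\sigma$ be the closed tube of radius $r$ around the resulting curve. The tube $Z_0$ and the ends of all the tubes miss $\operatorname{supp}u$.

Suppose that some $Z_\sigma$ meets $\operatorname{supp}u$, and take the least such $\sigma$. Then $u=0$ inside $Z_\sigma$, and the contact occurs on the lateral boundary. This boundary is a smooth timelike hypersurface, which contradicts Holmgren's theorem. $\Box$

We say that body $j$ is *frozen* at time $t$ if $u=0$ in a space-time neighbourhood of $\{t\}\times\partial B_j(t)$. Put $\Lambda=R_j/(1-\theta)$, and let $c_{j1}$ be the first component of $c_j$.

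**Lemma 5.** *Let $h=c_{j1}(t_0)+R_j+3\Lambda$. If $u=0$ on $\{|t-t_0|<16\Lambda,\ x_1>h\}$, then body $j$ is frozen at $t_0$.*

*Proof:* Put $\kappa=\frac\pi4(1-\theta)$ and $\theta'=\theta+\kappa$, so that $\frac34<\theta'<1$. Given $y_0$ with $|y_0|=R_j$, consider the path which joins $y_0$ to the pole $R_je_1$ along a shortest great circle arc, and then follows the axis up to $(R_j+4\Lambda)e_1$.

For each $y$ on this path, define a curve $\gamma_y$ on $|t-t_0|\le15\Lambda$ as follows. It starts from $\gamma_y(t_0)=c_j(t_0)+y$. As $|t-t_0|$ increases, $\gamma_y-c_j$ slides along the arc with speed $\kappa$ until it reaches the pole. From then on, or at once if $y$ is on the axial part of the path, $\gamma_y$ moves in the direction $e_1$ with speed $\theta'$. These curves depend continuously on $y$ and have Lipschitz constant $\theta'$. They never enter the interior of the $j$-th tube, because $\theta'>\theta$.

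The slide lasts at most $\pi R_j/\kappa=4\Lambda$, and it ends at a height $x_1\ge h-7\Lambda$. In the remaining time the curve climbs by more than $8\Lambda$. So both ends of every curve lie above the height $h$. The curve with $y=(R_j+4\Lambda)e_1$ lies entirely above it.

While a curve is at height at most $h$, its distance from $c_j(t)$ is at most
$$R_j+(\theta+\theta')\,7\Lambda/\theta'\le15\Lambda .$$
The other balls are at distance at least $16\Lambda$ from $c_j(t)$. Thus $\Box u=0$ near all the curves. Lemma 4 shows that $u=0$ near $(t_0,c_j(t_0)+y_0)$. $\Box$

*Step 4. A frozen body is anchored*

**Lemma 6.** *If body $j$ is frozen on a compact interval $J$ of length at least $4\Lambda$, then*
$$|c_j(t)-c_j(t')-v(t-t')|\le2R_j\qquad\text{for }t,t'\in J .$$

*Proof:* Put $\bar U=\partial_t-v\cdot\nabla$ and $\Delta_v=\Delta-(v\cdot\nabla)^2$, so that $\Box=\Delta_v-U\bar U$. Let $u_j$ be $u$ multiplied by the indicator function of the $j$-th tube. It is smooth for $t$ near $J$. Put $\sigma_j=\mu_j+\bar Uu_j$. From $\mu+\bar Uu=\Delta_v\phi$ we get $U\sigma_j=\Delta_vu_j$. For any smooth $W$ with $\Box W=0$, integration by parts then gives
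$$\frac d{dt}\int(\sigma_jW-u_jUW)\,dx=\int\mu_j\,UW\,dx,\qquad t\in J. \tag{3.9}$$
Taking $W=1$, we see that $Q=\int\sigma_j\,dx$ is constant on $J$.

We show that $Q>0$. Let $t_0$ be the midpoint of $J$. Choose $x_0$ with $\mu_j(t_0,x_0)>0$, and a unit vector $\nu$ orthogonal to $x_0-c_j(t_0)$. Put $s=t-t_0-(x-x_0)\cdot\nu$. On $B_j(t_0\pm2\Lambda)$ we have
$$\pm s\ge2\Lambda(1-\theta)-R_j=R_j .$$
Take $W=g(s)$, where $g$ is smooth and non-decreasing, $g=0$ for $s\le-R_j$, $g=1$ for $s\ge R_j$, and $g'(0)>0$. Integrating (3.9) over $|t-t_0|\le2\Lambda$ gives
$$Q=(1-v\cdot\nu)\int_{t_0-2\Lambda}^{t_0+2\Lambda}\!\int\mu_j\,g'(s)\,dx\,dt>0 .$$

Next take $W=P(x-vt)$, where $P$ is a polynomial with $\Delta_vP=0$. Then (3.9) shows that $\int\sigma_jP(x-vt)\,dx$ is constant on $J$. Suppose that the balls $B_j(t)-vt$ and $B_j(t')-vt'$ are disjoint. A linear change of variables turns $\Delta_v$ into $\Delta$. By the Runge theorem for harmonic functions, a function harmonic near a compact set with connected complement is a uniform limit of harmonic polynomials on that set. So we can let $P$ tend uniformly to $1$ on the first ball and to $0$ on the second. This gives $Q=0$, a contradiction. $\Box$

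*Step 5. Removing the bodies one by one*

Let $0<\varepsilon<1/2$. Since $c_{j1}(t)=o(|t|)$, the maximum
$$a=\max_{j,t}\big(c_{j1}(t)+R_j-\varepsilon|t|\big)$$
is attained at some $j$ and some time $t_\varepsilon$. We restrict $\varepsilon$ to a sequence tending to zero along which $j$ is the same.

The region $\Omega=\{x_1>a+\varepsilon|t|\}$ meets no tube. For $(t_0,x)\in\Omega$ and $\sigma\ge0$, the curves $t\mapsto x+(\sigma+\frac12|t-t_0|)e_1$ stay in $\Omega$. When $\sigma+|t-t_0|$ is large, they lie in the region (3.7) with parameter $1/10$. By Lemma 4, $u=0$ on $\Omega$.

Let $J_\varepsilon=\{|t|\le|t_\varepsilon|+\varepsilon^{-1/2}\}$, with $\varepsilon$ small. For $t_0\in J_\varepsilon$ and $|t-t_0|<16\Lambda$ we have
$$a+\varepsilon|t|\le c_{j1}(t_\varepsilon)+R_j+\sqrt\varepsilon+16\varepsilon\Lambda\le c_{j1}(t_\varepsilon)+R_j+\tfrac12\Lambda .$$
By Lemma 5, body $j$ is therefore frozen at every time in the set
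$$\{t_0\in J_\varepsilon:\ c_{j1}(t_0)\ge c_{j1}(t_\varepsilon)-\tfrac52\Lambda\}.$$
Let $J$ be the connected component of this set which contains $t_\varepsilon$. It contains $[t_\varepsilon-2\Lambda,t_\varepsilon+2\Lambda]$. Since $v_1=0$, Lemma 6 gives the better bound $c_{j1}\ge c_{j1}(t_\varepsilon)-2\Lambda$ on $J$. By continuity, $J=J_\varepsilon$.

Letting $\varepsilon\to0$, we conclude that body $j$ is frozen at all times. Lemma 6 gives the asserted bound on $c_j$. The function $u_j$ is now smooth on $\mathbb R^4$, is supported in the $j$-th tube and satisfies $\Box u_j=U\mu_j$. Kirchhoff's formula with a sufficiently early initial time gives
$$u_j=\mathcal G_{\rm ret}(U\mu_j)=U\mathcal G_{\rm ret}\mu_j .$$
This proves the theorem for body $j$.

Finally, $u-u_j=U\mathcal G_{\rm ret}\sum_{i\ne j}\mu_i$ still satisfies (3.7), with larger constants. Steps 3–5 did not use the silence of the source except through (3.7). They can therefore be applied to the remaining bodies, and induction completes the proof of Theorem 3. $\Box$

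**Remark 2.** Recurrence cannot be dropped from Theorem 3. Let $X(t)=(b^2+\theta^2t^2)^{1/2}e_1$ and $\mu=\delta(x-X(t))+\delta(x+X(t))$. The plane $t-x\cdot\nu=s$ meets the two world lines at the roots of $(t-s)^2=\nu_1^2(b^2+\theta^2t^2)$. The sum of these roots is linear in $s$, and its derivative is $F(s,\nu)$. So $F$ does not depend on $s$, and for large $b$ a mollification of $\mu$ is a silent source whose bodies accelerate. This is why our method gives divergence of the distances only in density.

### 3.5. The balance of forces

**Proposition 2.** *Let $\mu$ and $v$ be as in Theorem 3, and put $b_j=c_j(0)$ and $K_j=\{|y-b_j|\le3R_j\}$. There are non-zero functions $0\le\bar\mu_j\in L^2$, supported in $K_j$, such that*
$$\mathcal G_{\rm ret}\mu_j(t,x)=(G_v*\bar\mu_j)(x-vt)\qquad\text{for }x-vt\notin K_j. \tag{3.10}$$
*If in addition $\phi=\mathcal G_{\rm ret}\mu$ satisfies (3.4), then $N=1$.*

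*Proof:* Put $\phi_j=\mathcal G_{\rm ret}\mu_j$ and $y=x-vt$. By Theorem 3, $\mu_j$ is supported in $\{y\in K_j\}$, and outside this set $\phi_j$ depends only on $y$. Along a sequence $T\to\infty$, the averages
$$\frac1{2T}\int_{-T}^T\mu_j(t+s,x+vs)\,ds$$
converge weakly in $L^2_{\rm loc}$ to a function $\bar\mu_j(y)$ with integral at least $q$. Averaging commutes with $\mathcal G_{\rm ret}$ and does not change $\phi_j$ for $y\notin K_j$. This proves (3.10).

The mean self-force vanishes. To see this, we use the identity
$$\mu_j\,\partial_a\phi_j=-\partial_t(\partial_t\phi_j\,\partial_a\phi_j)+\operatorname{div}(\partial_a\phi_j\nabla\phi_j)+\tfrac12\partial_a\big((\partial_t\phi_j)^2-|\nabla\phi_j|^2\big),$$
and integrate it against $\chi(y/L)$ over $|t|\le T$, with $L$ large. On $\{|y|\le3L\}$ at time $t$, the function $\phi_j$ agrees with the solution having zero data at time $t-C_L$. So its energy there is bounded uniformly in $t$. By (3.10), $|\partial\phi_j|\le CL^{-2}$ where the cut-off is not constant. Hence
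$$\Big|\int_{-T}^T\!\int\mu_j\nabla\phi_j\,dx\,dt\Big|\le C_L+CTL^{-2}.$$
After division by $2T$, the right side tends to zero as $T\to\infty$ and then $L\to\infty$.

The balls $K_j$ are disjoint by (3.1). Dividing (3.4) by $2T$ and using (3.10), we therefore obtain, for every $i$,
$$\sum_{j\ne i}F_{ij}=0,\qquad F_{ij}=\iint\bar\mu_i(y)\bar\mu_j(y')\nabla G_v(y-y')\,dy\,dy'=-F_{ji}.$$
Take the scalar product with $M_v^{-1}b_i$ and sum over $i$. By (2.3),
$$\sum_{i<j}\iint\bar\mu_i(y)\bar\mu_j(y')\,\frac{(b_i-b_j)\cdot(y-y')}{\big((y-y')\cdot M_v(y-y')\big)^{3/2}}\,dy\,dy'=0 .$$
On the support of the integrand,
$$|y-y'-(b_i-b_j)|\le3R_i+3R_j<|b_i-b_j| .$$
So every term of the sum is positive, and the sum must be empty. $\Box$

*Proof of Theorem 1:* Suppose that the theorem fails. Then for each $k$ there is a solution in $\mathcal S_A$ which is an $N$-body state of accuracy $\eta_k=k^{-2}$ on an interval $J_k$ of length at least $k^2$, and such that a fraction greater than $\delta$ of the times in $J_k$ are *close*. By this we mean that $\min_{i\ne j}|c_i^k-c_j^k|\le D$. Put
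$$g_k(t)=\int_{H_{\eta_k}(t)}n^k\,dx+\|(\phi^k-\mathcal G_{\rm ret}\mu^k)(t)\|_{L^8}^8+\|(\phi^k-\mathcal G_{\rm adv}\mu^k)(t)\|_{L^8}^8 .$$
By Lemma 3, the mean of $g_k$ over $J_k$ is at most $Ck^{-2}$. Divide $J_k$ into equal intervals of length between $k$ and $2k$. In a proportion at least $\delta/2$ of them, the fraction of close times is at least $\delta/2$. One of these intervals, $I_k$, satisfies
$$\int_{I_k}g_k\,dt\le\frac{C}{\delta k}. \tag{3.11}$$

We now select times at which the limit configuration is recurrent. Let $X$ be the set of families $\xi=(d_{ij})_{i<j}$ in which each $d_{ij}$ is either a $2$-Lipschitz function $\mathbb R\to[0,\infty)$ or identically $\infty$. With pointwise convergence in $[0,\infty]$, the space $X$ is compact and metrizable. Time translations $\xi\mapsto\xi^t$ form a continuous flow on it. Extend the curves $c_j^k$ to $\mathbb R$ by constants, and put $\xi_k=(|c_i^k-c_j^k|)_{i<j}$. Along a subsequence, the probability measures
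$$\frac1{|I_k|}\int_{I_k}\delta_{\xi_k^t}\,dt$$
converge weakly to an invariant probability measure $\mathsf P$. The closed set $E=\{\min d_{ij}(0)\le D\}$ has $\mathsf P(E)\ge\delta/2$.

For $L\in\mathbb N$, let $X_L$ be the set of $\xi$ such that each $d_{ij}(0)$ is either at most $L$ or infinite. These Borel sets exhaust $X$. By Birkhoff's theorem, for almost every $\xi\in X_L$ the set $\mathcal T=\{t:\xi^t\in X_L\}$ has a positive density as $t\to+\infty$ and as $t\to-\infty$. This implies that $\operatorname{dist}(t,\mathcal T)=o(|t|)$.

Choose $L$ and such a $\xi$ in $E\cap\operatorname{supp}\mathsf P$. Since $\xi\in\operatorname{supp}\mathsf P$, along a further subsequence there are $t_k\in I_k$ with
$$\operatorname{dist}(t_k,\partial I_k)\to\infty,\qquad\xi_k^{t_k}\to\xi .$$
Relabel the bodies so that $d_{12}(0)\le D$, and so that $d_{1j}$ is finite exactly for $2\le j\le N'$. Translate the $k$-th solution so that $(t_k,c_1^k(t_k))$ becomes the origin.

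By the Arzelà–Ascoli theorem, the first $N'$ curves converge along a subsequence to a configuration on $\mathbb R$. It is recurrent by the choice of $\xi$. The other tubes leave every compact set. Any compact set disjoint from the limit tubes lies in $\{t\in I_k,\ x\in H_{\eta_k}(t)\}$ for large $k$. So Definition 2 and (3.11) give the hypotheses of Proposition 1.

We obtain a silent source on a recurrent configuration of $N'\ge2$ bodies which satisfies (3.4). This contradicts Proposition 2. $\Box$

*Proof of Corollary 1:* The number $M_j$ of stars in $f_j$ is constant and positive. We have $1-|p|/p^0\ge\frac12(p^0)^{-2}$. Hence the Cauchy–Schwarz inequality and Lemma 1, applied to $f_j$, give
$$1-|\dot c_j|\ge\frac1{2M_j}\iint\frac{e^{3\phi}f_j}{(p^0)^2}\ge\frac12\Big(\frac1{M_j}\iint\frac{e^{3\phi}f_j}{p^0}\Big)^2\ge\frac12\Big(\frac{q(A,M_j)}{AM_j}\Big)^2 .$$
Thus $\theta<1$. The support of $f_j(t)$ lies within distance $R$ of $c_j(t)$. If the first alternative fails, then for some $t_0$ the solution is an $N$-body state of every accuracy on all intervals $[t_0,T]$, with $R_j=R$ and $m=\min_jM_j$. (If $\theta=0$, replace it by a small positive number.) Theorem 1, with $\delta$ arbitrary, gives the second alternative. $\Box$

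*Proof of Theorem 2:* Translate the solution so that $(t_k,c(t_k))$ becomes the origin. Along a subsequence the translated curves converge to a configuration with $N=1$, which is trivially recurrent. Hypotheses (a) and (b) of Proposition 1 hold by assumption. Hypothesis (c) follows from Lemma 3, because translates to infinity of a function in $L^8(\mathbb R^4)$ tend to zero locally. The conclusions now follow from Proposition 1, Theorem 3 and (3.10). $\Box$
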